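\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Unstable foliations and taut foliations in $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37D30, 57R30, 37C20}

\begin{abstract}
Let $f$ be a diffeomorphism of a closed $3$--manifold with a partially hyperbolic splitting $E \oplus E^u$, where the plane field $E$ need not split any further. Potrie and Hammerlindl asked whether $E^u$ is transverse to a foliation, as Burago and Ivanov had proved when $E$ contains a stable direction. Under the usual orientability assumptions we show that it is, and that the foliation is {\sl taut}, whenever $f$ preserves volume, contracts area along $E$, or has a nonwandering unstable foliation. As a consequence, an orientable $3$--manifold with a robustly transitive or a stably ergodic diffeomorphism carries a taut foliation, up to a double cover. The Weeks manifold and infinitely many other hyperbolic manifolds admit no such diffeomorphisms.
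\end{abstract}
\maketitle

\section{Introduction}

Let $f : M \longrightarrow M$ be a diffeomorphism of a closed $3$--manifold which preserves a splitting $TM = E \oplus E^u$, where the line field $E^u$ is uniformly expanded and dominates the plane field $E$. Splittings of this kind are forced by robust behaviour: if $f$ is robustly transitive, then $f$ or $f^{-1}$ has one (\cite{DPU}, \cite{BDP}). The line field is tangent to the {\sl unstable foliation}. The plane field, on the other hand, is not differentiable in general, and it is not clear that any foliation comes with it.

The {\sl strongly} partially hyperbolic case, in which $E = E^s \oplus E^c$ contains a contracted line field, is well understood in this respect. Burago and Ivanov \cite{BI}, continuing their work with Brin \cite{BBI}, proved that $E$ is then tangent to a {\sl branching foliation} and can be approximated by true foliations. Their theorem is the starting point of the classification results in \cite{BFFP}, \cite{HPsol} and \cite{potrie1}, among others. Its proof saturates curves by stable leaves, and the extension by Massoni \cite{massoni} also needs a vector field whose flow preserves $E$. When there is no stable direction, the available theorems either assume that a foliation exists (\cite{DPU}, \cite{potrie1}) or ask for additional regularity of $E$ (\cite{LTW}). Potrie \cite{potrie1} calls $f$ {\sl almost dynamically coherent} if some foliation is transverse to $E^u$, and singles out as a major problem whether this always holds. The question is raised again by Hammerlindl and Potrie in \cite{HPsurvey}. Here we solve it for the diffeomorphisms which arise from robust transitivity and stable ergodicity, and in fact for a larger class:

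\begin{quote} \it
Let $M$ and $E^u$ be orientable. If $f$ preserves volume, or contracts area along $E$, or has a nonwandering unstable foliation, then $E$ is tangent to a branching foliation and is a uniform limit of tangent plane fields of taut foliations.
\end{quote}

Our argument resembles one in a paper of S\'anchez-Gabites on unstable attractors \cite[Section 5]{SG}. There the flow is used to slide a section onto disjoint parallel copies of itself. Each copy represents the same cohomology class and no point lies on two of them, so a cup product has to vanish, and this restricts the topology of the phase space. We apply a similar device to the obstruction to integrability of a plane field. The dynamics produces many disjoint places, stacked along one short transversal, any of which can carry the obstruction. A plaque meets at most one of them, so the obstruction can be put where a given finite collection of plaques does not see it.

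Several ideas have been borrowed. Plane fields which are integrable outside finitely many holes go back to Thurston \cite{thurston}. Moving the obstruction changes the plaques, and we resolve this circularity with a fixed point argument of the kind used by Nash \cite{nash}. The sums over itineraries to which it is applied were suggested by the sums over words in \cite{DKN}.

\subsection{Outline of the paper} Section 2 introduces the class $\mathcal{N}$ of diffeomorphisms for which our method works. It contains those which preserve volume or contract area along $E$ (Proposition \ref{prop_area}).

In Section 3 we approximate $E$ by smooth plane fields which are integrable outside a collection of thin tubes. Proposition \ref{prop_family} says that these tubes come in stacks, and that the lack of integrability can be distributed at will within each stack. In Section 4 we choose the distribution so that the leaves through finitely many given points contain very large discs (Proposition \ref{prop_discs}).

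Section 5 contains the main result, Theorem \ref{thm_main}, which follows by passing to the limit. Section 6 turns to the question of which $3$--manifolds carry robustly transitive or stably ergodic diffeomorphisms \cite[Question 1]{potrie2}. Theorem \ref{thm_robust} shows that a taut foliation is necessary. This excludes many hyperbolic manifolds (Examples \ref{ex_weeks} and \ref{ex_lspaces}), which as far as we know are the first to be excluded. Two technical lemmas are proved in an appendix.

\subsection{Prerequisites}

\subsubsection{Partial hyperbolicity.} We refer to \cite{BDV} and \cite{HPS}. Throughout, $M$ is a closed connected $3$--manifold with a smooth Riemannian metric, and {\sl smooth} means $C^{\infty}$. Diffeomorphisms are of class $C^1$ unless we say otherwise, and they are compared in the $C^1$ topology.

We call $f$ {\sl partially hyperbolic} if there are a continuous invariant splitting $TM = E \oplus E^u$ with $\dim E^u = 1$ and constants $C, \mu > 1$ such that, for all $x \in M$ and $n \geq 0$,
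\[ \|Df^n|_{E_x}\| \leq C \mu^{-n} \|Df^n|_{E^u_x}\| \quad \text{and} \quad \|Df^n|_{E^u_x}\| \geq C^{-1} \mu^n. \]
If only the first inequality is required, the splitting is {\sl dominated}. We say that $f$ {\sl contracts area along $E$} if $|\det Df^n|_E|$ tends to zero uniformly. All these conditions are open, and the bundles depend continuously on $f$.

The bundle $E^u$ is uniquely integrable, and its leaves form the unstable foliation. No leaf is closed, since its backward iterates would be arbitrarily short. When $E^u$ is oriented we denote by $e$ its positive unit vector field, which generates a continuous flow.

\subsubsection{Smooth plane fields.} A curve is {\sl horizontal}, and a surface is {\sl integral}, if it is tangent to the plane field $\xi$ under consideration. We say that $\xi$ is {\sl integrable} on an open set if it is tangent to a smooth foliation there.

In coordinates $(p,z) \in \mathbb{R}^2 \times \mathbb{R}$, a plane field transverse to $\partial_z$ has an equation $dz = A$. The {\sl slope} $A$ is a linear form in $dp$ with coefficients depending on $(p,z)$. Paths in the $p$--plane have horizontal {\sl lifts}, found by solving a differential equation. We shall use two elementary facts.
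\begin{enumerate}
	\item[(a)] If a lift meets an integral graph, it stays in that graph while the path stays in its domain.
	\item[(b)] Suppose that a smooth family of horizontal curves issues from one point and lies in an open set where $\xi$ is integrable. Then it lies in a single leaf, so the endpoints trace horizontal curves.
\end{enumerate}

\subsubsection{Foliations and branching foliations.} A {\sl foliation} without further qualification is a two--dimensional $C^0$ foliation whose leaves are $C^1$ and tangent to a continuous plane field. It is {\sl taut} if a smooth closed transversal passes through every point.

Let $E$ be a continuous plane field, and let $\Phi$ be the flow of a smooth vector field transverse to it. A {\sl complete surface} tangent to $E$ is a $C^1$ immersion $\iota : L \longrightarrow M$ tangent to $E$, where $L$ is a connected surface without boundary and the induced metric is complete. Two of them, possibly equal, {\sl cross} if there are paths $\gamma$ in $L$ and $\gamma'$ in $L'$ and a continuous function $u$ such that
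\[ \iota' \gamma'(s) = \Phi_{u(s)}(\iota \gamma(s)) \ \text{ for } 0 \leq s \leq 1, \qquad u(0) < 0 < u(1). \]
By restricting to a subinterval one can make $\sup |u|$ as small as desired. A {\sl branching foliation} is a family of complete surfaces tangent to $E$ which cover $M$ and do not cross. We need the following result, which involves no dynamics.

\begin{theorem}[{\cite[Theorem 7.2]{BI}}] \label{thm_BI} If a transversely orientable continuous plane field $E$ on a closed orientable $3$--manifold is tangent to a branching foliation, then for every $\varepsilon > 0$ there is a foliation whose tangent planes make an angle less than $\varepsilon$ with $E$.
\end{theorem}

\section{Nonwandering unstable foliations. Definition and first properties}

By a {\sl transverse disc} we mean a smoothly embedded open disc transverse to $E^u$.

\begin{definition} The unstable foliation is {\sl nonwandering} if every transverse disc is met at least twice by some leaf. We denote by $\mathcal{N}$ the set of partially hyperbolic diffeomorphisms which are limits of partially hyperbolic diffeomorphisms with a nonwandering unstable foliation.
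\end{definition}

\begin{example} \label{ex_dense} If a finite union of unstable leaves is dense in $M$, it meets every transverse disc in an infinite set. Hence the unstable foliation is nonwandering.
\end{example}

\begin{lemma} \label{lem_returns} Suppose that the unstable foliation is nonwandering. Then for every $N$ and every transverse disc $D$, some leaf meets $D$ in at least $N$ points. Moreover, the lift of the foliation to a finite cover is nonwandering.
\end{lemma}
\begin{proof} A leaf which meets $D$ twice defines a holonomy map from a subdisc $D_1 \subseteq D$ onto a subset of $D$ disjoint from $D_1$. Any leaf which meets $D_1$ in $k$ points then meets $D$ in at least $2k$ points, and the first assertion follows by induction.

In a cover of degree $d$, take a small transverse disc and a leaf which meets its projection in $d+1$ points. The corresponding points of the disc lie on at most $d$ lifted leaves, so two of them lie on the same one.
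\end{proof}

\begin{proposition} \label{prop_area} Let $f$ be a diffeomorphism of $M$.
\begin{enumerate}
	\item If $f$ is partially hyperbolic and contracts area along $E$, then $f \in \mathcal{N}$.
	\item If $f$ preserves a smooth volume and has a dominated splitting $E \oplus E^u$ with $\dim E^u = 1$, then it satisfies the hypotheses of {\rm (1)}.
\end{enumerate}
\end{proposition}
\begin{proof} (1) The hypotheses are open, so it is enough to show that the unstable foliation is nonwandering when $f$ is smooth. Suppose that every leaf meets the transverse disc $D$ at most once. We may shrink $D$ so that it is uniformly transverse to $E^u$. Every leaf also meets $D_n = f^{-n}(D)$ at most once. By domination the tangent planes of $D_n$ converge uniformly to $E$, and by area contraction ${\rm area}(D_n) \rightarrow \infty$.

Cover $M$ by finitely many foliation boxes, each with a smooth transversal of finite area. In each box, holonomy maps $D_n$ injectively into the transversal. The unstable holonomies of a smooth diffeomorphism are absolutely continuous, and their Jacobians are bounded away from $0$ and $\infty$ in terms of the length of the plaques and the angles of the transversals with $E^u$ (\cite{BP}, \cite{PS}). Thus ${\rm area}(D_n)$ is bounded, a contradiction.

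(2) Put $\Lambda = \|Df^n|_{E^u_x}\|$ and $a = |\det Df^n|_{E_x}|$. The product $a \Lambda$ is bounded away from $0$ and $\infty$, and domination gives $a \leq C^2 \mu^{-2n} \Lambda^2$. Hence $\Lambda^3 \geq c \mu^{2n}$ for some $c > 0$. So $\Lambda$ grows, and $a$ decays, exponentially.
\end{proof}

The next lemma is a variant of an observation in \cite{BBI}.

\begin{lemma} \label{lem_taut} Let $f \in \mathcal{N}$, with $E^u$ orientable. Every foliation transverse to $E^u$ is taut, and none of its leaves is a sphere.
\end{lemma}
\begin{proof} Transversality is an open condition, so we may assume that the unstable foliation of $f$ is itself nonwandering. Let $\varphi$ be the flow of $e$, and let $x \in M$. The endpoints of the positively transverse paths which start at $x$ form an open set $I^{+}$, because the tangent plane field of the foliation is continuous. Similarly, the initial points of those which end at $x$ form an open set $I^{-}$.

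Take a transverse disc $D$ through $x$ so small that $\varphi_1(D) \subseteq I^{+}$, that $\varphi_{-1}(D) \subseteq I^{-}$, and that orbits need time greater than $2$ to return to $D$. The last condition can be met since $x$ is not periodic. There are $y \in D$ and $T > 2$ with $\varphi_T(y) \in D$. Go from $x$ to $\varphi_1(y)$, follow the orbit to $\varphi_{T-1}(y)$, and return to $x$. After smoothing, this is a closed transversal through $x$.

If some leaf were a sphere, then by Reeb's stability theorem \cite{CC} the leaves would be the fibres of a sphere bundle over a circle. The return map of $\varphi$ to a fibre would have a periodic point, which would give a closed unstable leaf.
\end{proof}

\section{Plane fields with holes: moving the obstruction along a transversal}

In this section and the next one we assume that $f \in \mathcal{N}$ and that $E^u$ is oriented. We fix a smooth vector field $V$ which is {\sl positively transverse} to $E$, meaning that its component in $E^u$ is a positive multiple of $e$. We write $Q_r = [-r,r]^2$ and $s = 1/32$.

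\begin{definition} Let $\xi$ be a smooth plane field transverse to $e$. A {\sl hole} for $\xi$ is a smoothly embedded copy $H \subseteq M$ of $Q_1 \times [0,1]$, with coordinates $(p,\tau)$, such that
\begin{enumerate}
	\item[(H1)] $|dp(e)| < \frac{1}{20}\, d\tau(e)$ on $H$,
	\item[(H2)] $\xi = \ker d\tau$ at the points of $H$ where $\tau \leq s$ or $\tau \geq 1-s$.
\end{enumerate}
The {\sl core} of $H$ is $Q_{1/2} \times [s,1-s]$.
\end{definition}

The following version of Thurston's construction \cite{thurston} is proved in the appendix.

\begin{lemma} \label{lem_holes} There are a smooth plane field $\xi$ transverse to $e$ and finitely many holes $H_1, \ldots, H_J$, with disjoint interiors, such that $\xi$ is integrable outside their cores.
\end{lemma}

A {\sl cell} is a smoothly embedded copy $P \subseteq M$ of $Q_{0.9} \times [0,1]$, with coordinates $(p,\tau)$, in which $V$ is a positive multiple of $\partial_{\tau}$. Its {\sl bottom} and {\sl top} are the discs $\tau = 0$ and $\tau = 1$. Its {\sl fibres} are the segments $\{p\} \times [0,1]$, and a fibre is {\sl central} if $p \in {\rm int}\ Q_{1/2}$. A {\sl tube} around that fibre is the union of the fibres over a closed disc which contains $p$ in its interior.

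Given $N$, we denote by $\Sigma$ the product of $J$ simplices
\[ \Sigma = \Big\{ w = (w_{j,i})_{1 \leq j \leq J,\, 1 \leq i \leq N} : \ w_{j,i} \geq 0, \ \sum_i w_{j,i} = 1 \text{ for every } j \Big\}. \]

\begin{proposition} \label{prop_family} For every $N \geq 1$ and $\varepsilon > 0$ there are cells $P_1, \ldots, P_J$ with the following properties.
\begin{enumerate}
	\item For each $j$, some segment of a $V$--orbit of length less than $\varepsilon$ contains in its interior $N$ different central fibres of $P_j$.
	\item For each $j$ choose any $N$ different central fibres of $P_j$, and any tubes $S_{j,1}, \ldots, S_{j,N}$ around them. Then there are smooth plane fields $\zeta_w$, depending continuously in the $C^1$ topology on $w \in \Sigma$, such that every $\zeta_w$
	\begin{enumerate}
		\item makes an angle less than $\varepsilon$ with $E$,
		\item is tangent to the top and the bottom of each cell,
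		\item is integrable outside the union of the tubes $S_{j,i}$ with $w_{j,i} > 0$.
	\end{enumerate}
\end{enumerate}
\end{proposition}
\begin{proof} Take $\xi$ and $H_1, \ldots, H_J$ from Lemma \ref{lem_holes}. Choose $f'$, with a nonwandering unstable foliation, so close to $f$ that its unstable field $e'$ is transverse to $\xi$ and satisfies (H1). We also require that its invariant plane field make an angle less than $\varepsilon/2$ with $E$, and that $V$ be positively transverse to that plane field.

By Lemma \ref{lem_returns} there is $T$ such that, for each $j$, an orbit segment of $e'$ of length less than $T$ crosses the disc ${\rm int}\ Q_{1/2} \times \{0\}$ of $H_j$ at $N$ different points. As $e'$ is uniquely integrable, orbits of $C^0$--close vector fields stay close to those of $e'$ for time $T$. So all the unit vector fields in some $C^0$--open neighbourhood $\mathcal{U}$ of $e'$ have such segments. We take $\mathcal{U}$ so small that its members are transverse to $\xi$ and satisfy (H1), with $d\tau$ bounded below on them by a positive constant.

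Now fix a smooth diffeomorphism $g$ so close to $f'$ that its unstable field $e_g$ belongs to $\mathcal{U}$ and its plane field $E_g$ meets the two requirements above. Replacing $g$ by its square, we assume that it preserves the orientation of $E^u_g$. Let $\mu > 1$ be a partial hyperbolicity constant for $g$, and put $\Lambda_k(x) = \|Dg^k|_{E^u_g(x)}\|$. The integer $n$ will be large, and $C$ will denote various constants which do not depend on it.
\medskip

{\it Step 1.} Construction of the cells, and proof of (1).
\begin{proof} By domination,
\begin{equation} \label{eq_V} C^{-1} \Lambda_k(x) \leq |Dg^k V(x)| \leq C \Lambda_k(x) \quad \text{for all } k \geq 0, \end{equation}
and the unit vector field $V_n$ in the direction of $(g^n)_{*} V$ converges uniformly to $e_g$. Thus $V_n \in \mathcal{U}$ for large $n$. Since $\Lambda_n \geq C^{-1} \mu^{n-k} \Lambda_k$, every segment $I$ of a $V$--orbit satisfies
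\begin{equation} \label{eq_length} {\rm length}(g^k I) \leq C \mu^{k-n}\, {\rm length}(g^n I) \quad \text{for } 0 \leq k \leq n. \end{equation}

By (H1), the $V_n$--orbit of a point of $Q_{0.9} \times \{0\} \subseteq H_j$ stays in $H_j$ until it reaches $\tau = 1$. Along the way its length is at most $C$, and $p$ varies by less than $1/20$. These orbit segments form a flow box, and those which start in ${\rm int}\ Q_{0.55}$ cover the core. Let $P_j$ be the preimage of the flow box under $g^n$. As coordinates of $x \in P_j$ we use the initial point $p \in Q_{0.9}$ of the segment through $g^n(x)$, and the value of $\tau$ at $g^n(x)$. This makes $P_j$ a cell, and the cells have disjoint interiors.

Since $V_n \in \mathcal{U}$, some $V_n$--orbit segment of length at most $T + C$ contains in its interior the images of $N$ different central fibres of $P_j$. By (\ref{eq_length}) its preimage is shorter than $\varepsilon$ when $n$ is large.
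\end{proof}
\medskip

Let $\eta$ be the pullback of $\xi$ by $g^n$. It is transverse to $V$ and integrable outside the parts of the cells which lie over $Q_{0.55}$. If $v \in \eta_x$, then $Dg^n v$ lies in $\xi$, so its norm is comparable to that of its component in $E_g$. Therefore
\begin{equation} \label{eq_eta} |Dg^n v| \leq C \mu^{-n} \Lambda_n(x) |v| \quad \text{for } v \in \eta_x. \end{equation}
In particular the component of $v$ in $E^u_g$ has norm at most $C \mu^{-n} |v|$, and $\eta$ converges uniformly to $E_g$.

We shall modify $\eta$ in the interior of each cell separately, so we drop the index $j$. In $P$ the plane field $\eta$ has an equation $d\tau = A$, and by (H2) we have $A = 0$ unless $s < \tau < 1-s$. We give a tangent vector $u$ of $Q_{0.9}$ the norm $|u|$ which it has as a vector tangent to the bottom of $P$ in $M$. Linear forms in $dp$ get the dual norm. Let $m(p)$ be the minimum of $d\tau(V)$ on the fibre over $p$. Finally, fix a smooth function $\chi : Q_{0.9} \longrightarrow [0,1]$, independent of $n$, which equals $1$ on $Q_{0.7}$ and vanishes outside $Q_{0.8}$.
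\medskip

{\it Step 2.} There are numbers $\delta_n \rightarrow 0$ such that $|A| \leq \delta_n m$ and $|d\chi| \leq \delta_n m$ on $P$. Moreover, at any point of $P$, a plane $d\tau = B$ with $|B| \leq 2 \delta_n m$ makes an angle at most $C \delta_n$ with $\eta$.
\begin{proof} Let $x$ and $x'$ lie on the same fibre. By (\ref{eq_length}), the distance between $g^k(x)$ and $g^k(x')$ is at most $C \mu^{k-n}$. The function $\log \Lambda_1$ is uniformly continuous, so summing along the two orbits gives $\Lambda_n(x) \leq e^{o(n)} \Lambda_n(x')$, uniformly. Also $d\tau(V) \geq C^{-1} \Lambda_n$, by (\ref{eq_V}) and the choice of $\mathcal{U}$. Hence
\[ \Lambda_n(x) \leq C e^{o(n)} m(p) \quad \text{for every $x$ on the fibre over $p$.} \]

Let $v \in \eta_x$ be the vector which projects to $u$. The fibres have bounded length, $V$ is a fixed smooth vector field, and $\eta$ is uniformly transverse to $V$. Consequently $C^{-1} |u| \leq |v| \leq C |u|$. The coordinate $\tau$ is a fixed smooth function composed with $g^n$, so by (\ref{eq_eta})
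\[ |A(u)| = |d\tau(v)| \leq C |Dg^n v| \leq C \mu^{-n} e^{o(n)} m(p) |u|. \]
The bottom of $P$ is tangent to $\eta$, and on it $\chi$ is also a fixed smooth function composed with $g^n$. So the same estimate holds for $d\chi(u)$.

Finally, the vector of the plane $d\tau = B$ which projects to $u$ is
\[ v + \frac{(B-A)(u)}{d\tau(V)}\, V, \]
and the second term has norm at most $C \delta_n |v|$.
\end{proof}
\medskip

We now fix $n$ so large that (1) holds and that every plane as in Step 2, and $\eta$ itself, makes an angle less than $\varepsilon$ with $E$. Let the tubes $S_1, \ldots, S_N \subseteq P$ be given, and let $w = (w_1, \ldots, w_N)$ be a point of the simplex.
\medskip

{\it Step 3.} There is a continuous family of smooth slopes $A_w$ on $P$ such that $A_w = A$ outside $Q_{0.6} \times [s,1-s]$, and the plane field $d\tau = A_w$ is integrable outside the tubes $S_i$ with $w_i > 0$.
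\begin{proof} Write $p = (p_1,p_2)$. Starting at $(p,\tau)$, lift the line parallel to the $p_1$--axis until it reaches $p_1 = -0.9$, and let $t$ be the final value of $\tau$. The lift exists because $A$ vanishes near the top and the bottom. Then $(p,t)$ are new coordinates on $P$, and $t = \tau$ unless $s < \tau < 1-s$. In these coordinates $\eta$ has an equation
\[ dt = b(p_1,p_2,t)\, dp_2, \]
where $b = 0$ unless $s < t < 1-s$. Such a plane field is integrable on an open set exactly when $\partial b/\partial p_1 = 0$ there. So this derivative vanishes outside $Q_{0.55} \times [0,1]$.

Put $b_{\pm}(p_2,t) = b(\pm 0.9,p_2,t)$. Choose disjoint closed intervals $I_1, \ldots, I_N$ in $(-0.55,0.55)$, and smooth functions $\sigma_i$ which equal $0$ to the left of $I_i$ and $1$ to the right of it. Define
\[ b_w = b_{-} + \Big( \sum_i w_i \sigma_i(p_1) \Big) (b_{+} - b_{-}). \]
Since $b_{+} = b_{-}$ when $|p_2| \geq 0.55$, we have $b_w = b$ outside $Q_{0.55} \times [s,1-s]$. Moreover $\partial b_w/\partial p_1$ vanishes except over those rectangles $R_i = I_i \times [-0.55,0.55]$ for which $w_i > 0$.

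The $R_i$ are disjoint closed discs in ${\rm int}\ Q_{0.6}$. Hence there is a diffeomorphism $\theta$, supported in ${\rm int}\ Q_{0.6}$, which sends each $R_i$ into the base of $S_i$. Push the plane field $dt = b_w\, dp_2$ forward by $(p,t) \mapsto (\theta(p),t)$, and return to the coordinates $(p,\tau)$. The resulting slope is $A_w$.
\end{proof}
\medskip

The slopes $A_w$ may be enormous. We correct this by compressing the cell along its fibres.
\medskip

{\it Step 4.} Construction of $\zeta_w$.
\begin{proof} By compactness there is $0 < \beta \leq 1$ such that $\beta |A_w| \leq \delta_n m$ on $P$ for all $w$. Choose a diffeomorphism $\kappa$ of $[0,1]$ which is the identity near the endpoints and satisfies $\kappa' \leq \beta$ on $[s,1-s]$. The map
\[ h(p,\tau) = \big( p, \ \tau + \chi(p)(\kappa(\tau) - \tau) \big) \]
is a diffeomorphism of $P$ which preserves each fibre and is the identity near $\partial P$. It carries the plane $d\tau = A_w$ at $(p,\tau)$ to the plane with slope
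\[ B = (1 - \chi + \chi \kappa')\, A_w + (\kappa(\tau) - \tau)\, d\chi. \]

Recall that $A_w = 0$ unless $s < \tau < 1-s$. Over $Q_{0.7}$ we have $B = \kappa' A_w$, so $|B| \leq \delta_n m$. Elsewhere $A_w = A$, and its coefficient is at most $1$ wherever $A \neq 0$, so $|B| \leq |A| + |d\chi| \leq 2 \delta_n m$.

Define $\zeta_w$ in this way in each cell $P_j$, using the weights $w_{j,1}, \ldots, w_{j,N}$, and put $\zeta_w = \eta$ outside the cells. Property (a) follows from Step 2. Property (b) holds because $\zeta_w = \eta$ on the boundaries of the cells. Property (c) follows from Step 3, since $h$ preserves the tubes.
\end{proof}
\medskip

The proposition is proved.
\end{proof}

\section{Plane fields with large integral discs}

We first fix an atlas which depends only on $E$ and $V$. Take flow boxes of $V$ over small discs tangent to $E$ at their centres, and rescale them. This gives finitely many charts, indexed by $b$, with coordinates $(p,z)$ in $\{|p| < 2,\ |z| < 5\}$, and a number $\varepsilon_0 > 0$, such that:
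\begin{enumerate}
	\item[(i)] $V$ is a positive multiple of $\partial_z$;
	\item[(ii)] every plane which makes an angle less than $\varepsilon_0$ with $E$ has slope of norm at most $1$;
	\item[(iii)] the interiors of the sets $U_b = \{|p| \leq 1/2,\ |z| \leq 1\}$ cover $M$.
\end{enumerate}
Put $W_b = \{|p| < 1,\ |z| < 2\}$ and $K_b = \{|p| \leq 1,\ |z| \leq 4\}$. Choose continuous functions $\chi_b : M \longrightarrow [0,1]$, equal to $1$ on $U_b$ and with compact support in $W_b$. Choose $\rho > 0$ such that any path of length at most $3\rho$ which starts in $U_b$ stays in $W_b$. Finally, choose a finite subset $\Pi$ of the closed unit disc with the following property: in any chart, every point of a graph over the closed unit disc with slope at most $1$ is within intrinsic distance $\rho$ of a point over $\Pi$.

Let $\zeta$ be a smooth plane field within $\varepsilon_0$ of $E$. The lifts of the radii of the unit disc which start at $(0,t)$, where $|t| \leq 3$, sweep out a smooth graph contained in $K_b$. Each $x \in W_b$ lies on exactly one of these graphs, which we denote by $\Delta_b(x)$. It depends continuously on $x$ and on $\zeta$, the latter in the $C^1$ topology. By fact (b), it is an integral surface if $\zeta$ is integrable on a neighbourhood of it.

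\begin{proposition} \label{prop_discs} Let $X \subseteq M$ be finite, and let $R, \varepsilon > 0$. There is a smooth plane field $\zeta$ which makes an angle less than $\varepsilon$ with $E$ and is integrable on an open set $O \supseteq X$, such that for each $x \in X$ the closed ball of radius $R$ about $x$ in its leaf in $O$ is compact.
\end{proposition}
\begin{proof} Fix an integer $k \geq R/\rho$. An {\sl itinerary} of length $l$, where $0 \leq l \leq k$, is a sequence
\[ \alpha = (x_0; b_0, p_1, b_1, \ldots, p_l, b_l), \]
in which $x_0 \in X$, the $b_{\nu}$ are charts and $p_{\nu} \in \Pi$. Let $N_0$ be the number of itineraries, and put $N = N_0 + 1$.

Given a plane field $\zeta$, an itinerary determines points $x_1, \ldots, x_l$: the point $x_{\nu+1}$ is the point of $\Delta_{b_{\nu}}(x_{\nu})$ over $p_{\nu+1}$. This makes sense as long as $x_{\nu} \in W_{b_{\nu}}$. The {\sl last disc} of $\alpha$ is $\Delta_{b_l}(x_l)$, and its {\sl weight} is $\prod_{\nu=0}^{l} \chi_{b_{\nu}}(x_{\nu})$. The weight is taken to be zero if some $x_{\nu}$ is undefined, and it is then a continuous function of $\zeta$. We call $\alpha$ {\sl good} if $x_{\nu} \in U_{b_{\nu}}$ for all $\nu$. A good itinerary has weight $1$.

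We may assume that $\varepsilon < \varepsilon_0$, and that every path of length $\varepsilon$ which meets $K_b$ stays in the chart $b$. Apply Proposition \ref{prop_family} to $N$ and $\varepsilon$. It provides cells $P_j$ and short orbit segments $\ell_j$, each of which contains $N$ central fibres $F_{j,1}, \ldots, F_{j,N}$ of $P_j$.
\medskip

{\it Step 1.} Choice of the tubes.
\begin{proof} Let $\mathcal{B}_j$ be the set of charts $b$ such that $\ell_j$ meets $K_b$. For $b \in \mathcal{B}_j$, the segment $\ell_j$ lies in the chart $b$, over a single point $q_{j,b}$.

We may move $\ell_j$ to any sufficiently close orbit. It will still contain $N$ central fibres, lie in the charts of $\mathcal{B}_j$, and miss the other sets $K_b$. Under this motion each $q_{j,b}$ varies by a local diffeomorphism. Thus, keeping the sets $\mathcal{B}_j$ fixed, we can arrange that $|q_{j,b}| \neq 0, 1$ and that no ray from the origin of a chart contains two of these points.

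Take closed round discs $B_{j,b}$, centred at $q_{j,b}$, so small that they miss the origin and the unit circle and no ray from the origin meets two of them. We also require that the top and the bottom of $P_j$, near the ends of each $F_{j,i}$, be graphs over $B_{j,b}$. The closed region between these two graphs will be called the {\sl layer} of $F_{j,i}$ in the chart $b$. Its part over $q_{j,b}$ is exactly $F_{j,i}$.

Finally, take a tube $S_{j,i}$ around $F_{j,i}$ so thin that the following holds. For $b \in \mathcal{B}_j$ it lies in the layer of $F_{j,i}$, over the interior of $B_{j,b}$. For $b \notin \mathcal{B}_j$ it misses $K_b$.
\end{proof}
\medskip

Let $\zeta_w$ be the family which Proposition \ref{prop_family} associates with these tubes.
\medskip

{\it Step 2.} For any $w$, if a disc $\Delta = \Delta_b(x)$ of $\zeta_w$ meets $S_{j,i}$, then $b \in \mathcal{B}_j$, $|q_{j,b}| < 1$, and the point of $\Delta$ over $q_{j,b}$ belongs to $F_{j,i}$.
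\begin{proof} The first two assertions are clear from Step 1. Let $c$ be the arc of $\partial B_{j,b}$ formed by the points where rays from the origin first reach $B_{j,b}$. No tube meets $K_b$ over a segment from the origin to $c$. By fact (b), the part of $\Delta$ over $c$ is therefore a horizontal curve. The parts of $\Delta$ over the radii are horizontal by definition.

Any point of $B_{j,b}$ can be joined to $q_{j,b}$ within $B_{j,b}$ by moving along a radius to $c$, then along $c$, and then along another radius. Hence there is a horizontal curve in $\Delta$, lying over $B_{j,b}$, from a point of $S_{j,i}$ to the point over $q_{j,b}$. It starts in the layer of $F_{j,i}$. That layer is bounded by two integral graphs, so by fact (a) the curve cannot leave it.
\end{proof}
\medskip

{\it Step 3.} There is $w \in \Sigma$ such that, for the plane field $\zeta_w$, the last disc of every good itinerary misses all the tubes $S_{j,i}$ with $w_{j,i} > 0$.
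\begin{proof} For each $j$, the fibres $F_{j,1}, \ldots, F_{j,N}$ are disjoint compact sets. Choose continuous functions $\psi_{j,i} : M \longrightarrow [0,1]$ which equal $1$ on $F_{j,i}$ and whose supports are disjoint for different $i$.

Consider the itineraries $\alpha$ whose last chart $b$ satisfies $b \in \mathcal{B}_j$ and $|q_{j,b}| < 1$. For these let $y_j(\alpha,w)$ be the point of the last disc over $q_{j,b}$, and put
\[ c_{j,i}(w) = \sum_{\alpha} {\rm weight}(\alpha,\zeta_w) \cdot \psi_{j,i}(y_j(\alpha,w)). \]
Terms of weight zero are understood to vanish. These functions are continuous on $\Sigma$.

Each itinerary contributes to at most one value of $i$, and contributes at most $1$. Hence $\sum_i c_{j,i} \leq N_0$ for every $j$. The functions $d_{j,i} = \max\{0, 1 - c_{j,i}\}$ thus satisfy $\sum_i d_{j,i} \geq N - N_0 = 1$, and
\[ w \longmapsto \left( \frac{d_{j,i}(w)}{\sum_{i'} d_{j,i'}(w)} \right)_{j,i} \]
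is a continuous map from $\Sigma$ to itself. By Brouwer's theorem it has a fixed point $w$.

If $w_{j,i} > 0$, then $d_{j,i}(w) > 0$, so $c_{j,i}(w) < 1$. But by Step 2, a good itinerary whose last disc met $S_{j,i}$ would contribute $1$ to $c_{j,i}(w)$.
\end{proof}
\medskip

Let $\zeta = \zeta_w$ for this $w$, and let $O$ be the complement of the tubes with $w_{j,i} > 0$. Then $\zeta$ is integrable on $O$. The last disc of every good itinerary is contained in $O$, so it is integral. Itineraries of length zero show that $X \subseteq O$.
\medskip

{\it Step 4.} For $x \in X$, the closed ball of radius $k\rho$ about $x$ in its leaf is compact.
\begin{proof} Let $d$ be the distance in the leaf. We claim that if $l \leq k$ and $d(x,y) \leq l\rho$, then $d(y,x_l) \leq \rho$ for the final point $x_l$ of some good itinerary of length $l$ starting at $x$. For $l = 0$ this is clear.

Suppose that it holds for some $l < k$, and let $d(x,y') \leq (l+1)\rho$. Choose $y$ with $d(x,y) \leq l\rho$ and $d(y,y') < 2\rho$, and a good itinerary for $y$. Then $d(x_l,y') < 3\rho$. By the choice of $\rho$ and fact (a), $y'$ lies in the last disc of this itinerary. Hence it is within distance $\rho$ of a point $x_{l+1}$ of that disc over some $p_{l+1} \in \Pi$. Choosing $b_{l+1}$ with $x_{l+1} \in U_{b_{l+1}}$ extends the itinerary and proves the claim.

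It follows that the ball is a closed subset of a finite union of last discs, each of which is a compact subset of the leaf.
\end{proof}
\medskip

Since $k\rho \geq R$, this finishes the proof.
\end{proof}

\section{Taut foliations transverse to the unstable direction}

The passage to the limit is of a standard kind. We state it here and give the details in the appendix.

\begin{lemma} \label{lem_limit} Let $\zeta_k$ be smooth plane fields which converge uniformly to $E$ and are integrable on open sets $O_k$. Suppose that there are sets $X_k \subseteq O_k$ which converge to $M$ in the Hausdorff distance, and that the closed leafwise ball of radius $k$ about each point of $X_k$ is compact. Then $E$ is tangent to a branching foliation.
\end{lemma}

\begin{theorem} \label{thm_main} Let $M$ be a closed orientable $3$--manifold, and let $f \in \mathcal{N}$ have a splitting $E \oplus E^u$ with $E^u$ orientable. Then:
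\begin{enumerate}
	\item $E$ is tangent to a branching foliation.
	\item For every $\varepsilon > 0$ there is a transversely oriented taut foliation, with no spherical leaves, which is transverse to $E^u$ and whose tangent planes make an angle less than $\varepsilon$ with $E$.
\end{enumerate}
\end{theorem}
\begin{proof} Apply Proposition \ref{prop_discs} with $R = k$, $\varepsilon = 1/k$ and a finite $1/k$--dense set $X_k$. Lemma \ref{lem_limit} then gives (1). By Theorem \ref{thm_BI} there are foliations whose tangent planes are as close to $E$ as we please. Those which are close enough are transverse to $E^u$, and hence transversely oriented. By Lemma \ref{lem_taut} they are taut and have no spherical leaves.
\end{proof}

Together with Proposition \ref{prop_area}, this gives the announced answer to the question of Potrie and Hammerlindl.

\begin{corollary} \label{cor_adc} Let $f$ be a partially hyperbolic diffeomorphism of a closed $3$--manifold, with $M$ and $E^u$ orientable. If $f$ preserves a smooth volume, or contracts area along $E$, or has a nonwandering unstable foliation, then $f$ is almost dynamically coherent. The transverse foliation can be taken to be taut.
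\end{corollary}

In particular, for such diffeomorphisms the hypothesis of almost dynamical coherence can be removed from the results of \cite{potrie1}. The theory of taut foliations also constrains the plane field itself.

\begin{corollary} \label{cor_contact} Under the hypotheses of Theorem \ref{thm_main}, $E$ is a uniform limit of weakly symplectically fillable, universally tight contact structures. On a given $M$, the plane fields $E$ of all such diffeomorphisms represent only finitely many homotopy classes.
\end{corollary}
\begin{proof} Kazez and Roberts \cite{KR}, and independently Bowden \cite{bowden}, proved that a transversely oriented taut foliation without spherical leaves can be $C^0$--approximated by contact structures of this kind. Kronheimer and Mrowka \cite{KM} proved that weakly fillable contact structures on a closed $3$--manifold represent finitely many homotopy classes of plane fields.
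\end{proof}

\begin{remark} {\rm Two limitations should be kept in mind. The branching foliation in \cite{BI} is invariant under $f$, and we make no such claim for ours. Also, we say nothing about partially hyperbolic diffeomorphisms outside $\mathcal{N}$, for which the stacks of Proposition \ref{prop_family}(1) are not provided by our argument.}
\end{remark}

\section{Manifolds which carry robustly transitive diffeomorphisms}

A diffeomorphism is {\sl robustly transitive} if every diffeomorphism near it has a dense orbit. A volume preserving $C^{1+\alpha}$ diffeomorphism is {\sl stably ergodic} if every volume preserving $C^{1+\alpha}$ diffeomorphism which is $C^1$--close to it is ergodic. Volume always means a smooth volume.

\begin{theorem} \label{thm_robust} Let $M$ be a closed orientable $3$--manifold which carries one of the following:
\begin{enumerate}
	\item a volume preserving diffeomorphism with a dominated splitting,
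	\item a stably ergodic diffeomorphism,
	\item a robustly transitive diffeomorphism.
\end{enumerate}
Then $M$ or a double cover of $M$ has a transversely oriented taut foliation without spherical leaves. If $H^1(M;\mathbb{Z}_2) = 0$, then $M$ itself has one.
\end{theorem}
\begin{proof} It is enough to find an element of $\mathcal{N}$ on $M$. Indeed, there is then a diffeomorphism with a nonwandering unstable foliation. If its bundle $E^u$ is orientable, which is automatic when $H^1(M;\mathbb{Z}_2) = 0$, we apply Theorem \ref{thm_main}. Otherwise we lift the diffeomorphism to the double cover which orients $E^u$, and use Lemma \ref{lem_returns} first.

(1) After passing to the inverse if necessary, the dominating bundle is one--dimensional. Proposition \ref{prop_area} applies.

(2) A stably ergodic diffeomorphism can be approximated by volume preserving diffeomorphisms with a dominated splitting \cite{BFP}. This reduces the matter to (1).

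(3) By \cite{DPU} and \cite{BDP}, a robustly transitive diffeomorphism $f$ has a finest dominated splitting $E_1 \oplus \ldots \oplus E_r$ with $r \geq 2$. Moreover, volume is uniformly contracted along $E_1$ and uniformly expanded along $E_r$. If $r = 2$, then $f$ or $f^{-1}$ is partially hyperbolic and contracts area along its plane field, so it belongs to $\mathcal{N}$.

If $r = 3$, take a generic diffeomorphism $g$ near $f$. It is transitive, so by \cite{BC} the manifold $M$ is the homoclinic class of a hyperbolic periodic orbit. The stable and the unstable manifold of that orbit are therefore both dense. One of them is one--dimensional, and hence is a finite union of leaves tangent to an extremal bundle of $g$. By Example \ref{ex_dense}, $g$ or $g^{-1}$ belongs to $\mathcal{N}$.
\end{proof}

By Novikov's theorem \cite{CC}, a manifold as in Theorem \ref{thm_robust} is aspherical. The conclusion of the theorem is considerably stronger than this, as the following examples show.

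\begin{example} \label{ex_weeks} The Weeks manifold carries no robustly transitive diffeomorphism and no stably ergodic diffeomorphism.

{\rm This closed hyperbolic manifold has first homology group $\mathbb{Z}_5 \oplus \mathbb{Z}_5$, so $H^1(M;\mathbb{Z}_2) = 0$. Calegari and Dunfield \cite{CD} proved that it has no taut foliation.}
\end{example}

\begin{example} \label{ex_lspaces} The same is true of every Heegaard Floer $L$--space whose first homology group has odd order. In particular it is true of infinitely many closed hyperbolic $3$--manifolds.

{\rm An $L$--space has no transversely oriented taut foliation. This was proved for smooth foliations in \cite{OS1}, and extended in \cite{bowden} and \cite{KR} to foliations of the regularity considered here.

The double branched cover of any alternating knot is an $L$--space with homology of odd order \cite{OS3}. For hyperbolic examples, take the $(-2,3,7)$ pretzel knot. It is hyperbolic and its $18$--surgery is a lens space. Hence its $p$--surgery is an $L$--space for every integer $p \geq 18$ \cite{OS2}, with first homology group $\mathbb{Z}_p$. By Thurston's Dehn surgery theorem these manifolds are hyperbolic for large $p$, and we take $p$ odd.}
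\end{example}

On a surface other than the torus, a generic area preserving diffeomorphism has zero Lyapunov exponents, by the theorem of Ma\~n\'e and Bochi \cite{bochi}. We finish by observing that the manifolds above behave in the same way.

\begin{corollary} Let $M$ be a closed orientable $3$--manifold with $H^1(M;\mathbb{Z}_2) = 0$ which has no transversely oriented taut foliation. Then a $C^1$--generic volume preserving diffeomorphism of $M$ has all its Lyapunov exponents equal to zero almost everywhere.
\end{corollary}
\begin{proof} By \cite{RH} (see also \cite{ACW}), a generic volume preserving diffeomorphism of a closed $3$--manifold either has zero exponents almost everywhere or has a dominated splitting on all of $M$. Theorem \ref{thm_robust} excludes the second possibility.
\end{proof}

\section{Appendix}

We give here the two proofs which were postponed. Neither of them uses the diffeomorphism $f$.

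\begin{proof}[Proof of Lemma \ref{lem_holes}] Start with any smooth plane field transverse to $e$. Cover $M$ by the cubes $[-1,1]^3$ of finitely many charts $(p,z)$. Choose the charts so that, on the larger cubes $[-2,2]^3$, the slope of the plane field has norm less than $10^{-3}$ and $|dp(e)| < 10^{-3} dz(e)$. We shall modify the plane field once in each chart, by an amount which is arbitrarily small in the $C^0$ topology. These inequalities and the transversality to $e$ will therefore persist.

The inductive hypothesis is as follows. We have a plane field $\xi$, a compact set $Y$ containing the cubes already treated, and finitely many holes in $Y$ with disjoint interiors. Furthermore, $\xi$ is integrable on a neighbourhood of $Y$ minus the cores. At the beginning $Y = \emptyset$.

Let $dz = A$ be the equation of $\xi$ in the next chart, and let $\delta > 0$ be small. The constructions below are local, and are carried out on a neighbourhood of $[-3/2,3/2]^3$. The constants $C$ do not depend on $\delta$.
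\medskip

{\it Step 1. Inserting integral discs.} Tile the $p$--plane by the squares $Q = p_Q + [-\delta,\delta]^2$ with $p_Q \in (2\delta\mathbb{Z})^2$. Let $Q^{+}$ be the concentric square of side $3\delta$. Label the squares by $c(Q) \in \{0,1,2,3\}$, according to the parities of the coordinates of $p_Q/2\delta$. Different squares whose enlargements meet have different labels.

For $p \in Q^{+}$, let $t_Q(p,z)$ be the height at which the lift of the segment from $p$ to $p_Q$, started at $(p,z)$, ends. Let $dz = A_Q$ be the equation of $\ker dt_Q$. The slope $A_Q$ is a smooth function of $(p_Q,p,z)$, and it equals $A$ when $p = p_Q$. Hence, over $Q^{+}$, we have $|A_Q - A| \leq C\delta$, and the first derivatives of $A_Q$ are bounded by $C$.

Put $t_{Q,k} = (4k + c(Q))\delta$ for $k \in \mathbb{Z}$. Since $|t_Q - z| < \delta/100$ over $Q^{+}$, the slabs
\[ \{ p \in Q^{+}, \ |t_Q - t_{Q,k}| \leq \delta/4 \} \]
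are pairwise disjoint. Take a cutoff function $\lambda_{Q,k}$ supported in each slab, with derivative at most $C/\delta$, which equals $1$ on the inner slab $\{ p \in Q,\ |t_Q - t_{Q,k}| \leq \delta/8 \}$. Define a plane field $\xi_1$ by the slope
\[ A_1 = A + \sum_{Q,k} \lambda_{Q,k} (A_Q - A). \]
Then $|A_1 - A| \leq C\delta$, the first derivatives of $A_1$ are bounded by $C$, and $\xi_1 = \ker dt_Q$ on the inner slabs over $Q$.
\medskip

{\it Step 2. Clearing a neighbourhood of the grid.} Let $\sigma : \mathbb{R} \longrightarrow \mathbb{R}$ be smooth and nondecreasing, with $\sigma(x+2) = \sigma(x) + 2$ and $\sigma = 1$ on $[1/2,3/2]$. Put $r(p) = \delta \cdot (\sigma(p_1/\delta), \sigma(p_2/\delta))$. This map sends each $Q$ to itself and satisfies $|Dr| \leq C$. Near any point outside the squares $p_Q + [-\delta/2,\delta/2]^2$, one of its two components is constant.

Let $\Gamma(p,z) = (r(p),z')$ be the endpoint of the $\xi_1$--lift of the segment from $p$ to $r(p)$ which starts at $(p,z)$. Differentiating the equation of the lift, and using the bounds on $A_1$, gives
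\[ \partial_z z' = 1 + O(\delta), \qquad d_p z' = A_1(p,z) \circ (Dr - {\rm id}) + O(\delta). \]
Consequently
\[ \Gamma^{*}(dz - A_1) = dz - A_1 + O(\delta). \]
The kernel $\xi_2$ of this form has a slope $A_2$ with $|A_2 - A| \leq C\delta$. It has three further properties.
\begin{enumerate}
	\item It is integrable wherever a component of $r$ is locally constant, because there $\Gamma$ takes its values in a surface.
	\item It equals $\ker dt_Q$ on the inner slabs over $Q$, because there $t_Q \circ \Gamma = t_Q$.
	\item It equals $\xi$ near any point such that $\xi$ is integrable on the ball of radius $100\delta$ about that point. Indeed, fact (b) shows that $A_Q = A$ on the nearby slabs, so that $\xi_1 = \xi$ there, and $\Gamma$ moves points within the leaves of $\xi$.
\end{enumerate}

The boxes $H_{Q,k} = \{ p \in Q,\ t_{Q,k} \leq t_Q \leq t_{Q,k+1} \}$ tile the chart. Give them the coordinates $(p - p_Q)/\delta$ and $\tau = (t_Q - t_{Q,k})/4\delta$. For small $\delta$ we have $dt_Q(e) \geq dz(e)/2$, which implies (H1). Property (2) gives (H2). Thus the boxes are holes for $\xi_2$. By (1) and (2), $\xi_2$ is integrable outside their cores.
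\medskip

{\it Step 3. Patching.} The old cores lie in the interior of $Y$, so $\xi$ is integrable near $\partial Y$. By (3), when $\delta$ is small we have $\xi_2 = \xi$ on a neighbourhood of every box which meets $\partial Y$.

Take a cutoff function $\lambda$, supported in $[-3/2,3/2]^3$, which equals $1$ on $[-5/4,5/4]^3$. Keep $\xi$ on $Y$ and outside the chart, and elsewhere use the slope $A + \lambda(A_2 - A)$. The resulting plane field is smooth and within $C\delta$ of $\xi$. Add to the list of holes those boxes which meet $[-1,1]^3$ and are disjoint from $Y$. Add to $Y$ these boxes and the cube $[-1,1]^3$.

Any other box which meets the cube is either contained in $Y$ or meets $\partial Y$. In the second case the plane field is integrable near it. So the inductive hypothesis holds again. After the last chart we have $Y = M$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_limit}] We use the atlas of Section 4. Fix a nonprincipal ultrafilter on the positive integers. Limits, and the phrase ``almost all $k$'', refer to it.

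Call a sequence $y_k \in O_k$ {\sl admissible} if, for every $R$, the closed leafwise ball of radius $R$ about $y_k$ is compact for almost all $k$. Every point of $M$ is the limit of an admissible sequence. A sequence at bounded leafwise distance from an admissible one is also admissible.

Suppose that $y_k$ is admissible and lies in $U_b$ for almost all $k$. Horizontal curves of bounded length which start at $y_k$ cannot leave $O_k$. Hence, for almost all $k$, the disc $\Delta_b(y_k)$ of $\zeta_k$ lies in $O_k$ and is integral. We call it a {\sl plaque}. These plaques are graphs whose derivatives are given by the slopes of $\zeta_k$. By the Arzel\`a--Ascoli theorem they converge in the $C^1$ topology to a graph tangent to $E$.

Let $L_k$ be the leaf through $y_k$. Let $L$ be the set of sequences $y'_k \in L_k$ at bounded leafwise distance from $y_k$, with two sequences identified when their leafwise distance tends to zero. With the limit distance, $L$ is a complete length space. Define $\iota : L \longrightarrow M$ by $\iota(y'_k) = \lim y'_k$. Leafwise distances between points within $\rho$ of $y'_k$ can be computed in a plaque through $y'_k$. So $\iota$ identifies a neighbourhood of each point of $L$ isometrically with an open subset of a limit graph. Therefore $\iota$ is a complete surface tangent to $E$, and the surfaces obtained in this way cover $M$.

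Suppose that two of them cross, along paths $\gamma$ and $\gamma'$ with $\sup |u|$ very small. Choose a fine partition $0 = s_0 < \ldots < s_r = 1$ such that, on each interval $[s_{l-1},s_l]$, both $\iota\gamma$ and $\iota'\gamma'$ stay in the interior of one set $U_{b_l}$. Represent $\gamma(s_l)$ and $\gamma'(s_l)$ by admissible sequences $y^l_k$ and $\bar{y}^l_k$.

For almost all $k$, the points $y^{l-1}_k$ and $y^l_k$ lie on one plaque of the chart $b_l$, and $\bar{y}^{l-1}_k$ and $\bar{y}^l_k$ lie on another. By fact (a), the second plaque is strictly below, equal to, or strictly above the first. Which case occurs can be read off at either end of the interval. It is given by the sign of the small time that the flow of $V$ takes to reach $\bar{y}^l_k$ from the piece of leaf around $y^l_k$. This sign does not depend on the chart, so the same case occurs for all $l$. That is incompatible with $u(0) < 0 < u(1)$.
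\end{proof}

\end{document}
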